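\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Remarks}[Theorem]{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{{\rm d}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Universal inequalities under a lower Ricci bound]{Universal Inequalities for Membranes and Plates under a Lower Ricci Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove inequalities of Payne--P\'olya--Weinberger type for the Dirichlet, clamped plate and buckling problems on arbitrary bounded smooth domains of a complete noncompact manifold whose Ricci curvature is bounded below. No isometric immersion, upper curvature bound or convexity of the boundary is involved, and the constants are numerical. The estimates also hold on differential forms. For nonnegative Ricci curvature, we show that the Dirichlet eigenvalues satisfy $\lambda_k\le(2k-1)^2\lambda_1$ and that this is optimal for every $k$ in every dimension $n\ge2$. In particular, the best bound for $\lambda_2/\lambda_1$ in this class is $9$.
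\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$, $n\ge2$, be a complete connected noncompact Riemannian manifold without boundary. Let $\Omega\subset M$ be a bounded domain with smooth boundary and inward unit normal $\nu$. We are concerned with the fixed membrane, the clamped plate and the buckling problems
\begin{alignat}{3}
\Delta u&=\lambda u &\quad&\text{on }\Omega,&\qquad& u=0\ \text{ on }\partial\Omega,\label{D}\\
\Delta^2u&=\Gamma u &&\text{on }\Omega,&& u=\nabla_\nu u=0\ \text{ on }\partial\Omega,\label{C}\\
\Delta^2u&=\Lambda\Delta u &&\text{on }\Omega,&& u=\nabla_\nu u=0\ \text{ on }\partial\Omega,\label{B}
\end{alignat}
where $\Delta$ is the nonnegative Laplacian. Their eigenvalues $\lambda_k$, $\Gamma_k$, $\Lambda_k$, $k\ge1$, are listed in nondecreasing order with multiplicities.

An inequality between eigenvalues is called universal when it does not depend on $\Omega$. In 1956, Payne, P\'olya and Weinberger \cite{PPW} found the first ones. In $\R^n$, their inequality for the membrane reads
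\begin{equation}\label{ppw}
\lambda_{k+1}-\lambda_k\le\frac4{nk}\sum_{i=1}^k\lambda_i .
\end{equation}
Yang \cite{Yang} strengthened it to $\sum_{i\le k}(\lambda_{k+1}-\lambda_i)^2\le\frac4n\sum_{i\le k}(\lambda_{k+1}-\lambda_i)\lambda_i$, and Ashbaugh and Benguria \cite{AB92} determined the optimal bound for $\lambda_2/\lambda_1$. For the buckling problem, an inequality valid for all $k$ was obtained in 2006 by Cheng and Yang \cite{CY06}, and then by Wang and Xia \cite{WX} on spheres.

On a general manifold, the available results are extrinsic. Chen and Cheng \cite{CC} and El Soufi, Harrell and Ilias \cite{EHI} proved Yang's inequality with a correction involving the mean curvature of an isometric immersion into a Euclidean space. Cheng, Ichikawa and Mametsuka \cite{CIM} treated \eqref{C} in the same way. The intrinsic results we know of require special geometry or curvature bounds on both sides, see for instance \cite{CY09,CZY,Ed}. On the other hand, for closed manifolds and for the Neumann problem on convex domains, a lower curvature bound alone controls eigenvalue ratios, see \cite{Liu,Fu,TZ}. This raises the question of whether a lower Ricci bound suffices for \eqref{D}--\eqref{B} on arbitrary domains. To our knowledge this was open even for $\lambda_2/\lambda_1$ when $\Ric\ge0$.

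In this paper, we answer that question affirmatively. Assume that $\Ric\ge-Kg$ with $K\ge0$, and let $(\tau_k)$ be any one of the sequences $(\lambda_k)$, $(\sqrt{\Gamma_k})$, $(\Lambda_k)$. We show in Theorem~\ref{thmPPW} that
\begin{equation}\label{main}
\tau_{k+1}\le\frac{600}{k}\sum_{i=1}^k(\tau_i+nK).
\end{equation}
Theorem~\ref{thmYang} gives an inequality of Yang type for the membrane. Theorem~\ref{thmGap} bounds $\sqrt{\tau_{k+1}}-\sqrt{\tau_k}$ by a numerical multiple of $\sqrt{\tau_1+nK}$. When $\Ric\ge0$, we obtain in Theorem~\ref{thmSharp} the optimal inequality
\begin{equation}\label{sharp}
\lambda_k\le(2k-1)^2\lambda_1 .
\end{equation}

El Chami, Ginoux, Habib, Makhoul and Raulot \cite{EGHMR} set up \eqref{C} and \eqref{B} on differential forms. They compare the first eigenvalues of the three problems by using one clamped form as a test form for all of them. On Euclidean domains they produce new eigenforms by multiplying by parallel forms, and they bring in curvature through the Weitzenb\"ock formula for forms vanishing on the boundary. In Section~\ref{s2}, we give a criterion which locates eigenvalues of all three problems in a given interval. We then construct an exact $1$-form $\dd G$ which is almost parallel in a weighted sense. New test forms are obtained by multiplying by ${\rm e}^{{\rm i}\beta G}$ and a suitable amplitude. The eigenvalue estimates are proved in Section~\ref{s3}.

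The constant in \eqref{sharp} is the only one claimed to be optimal. We do not determine the best constants for the two plate problems, nor the best bound for $\lambda_{k+1}/\lambda_k$ when $k\ge2$.

\section{Clamped test forms and almost parallel forms}\label{s2}

From now on we assume $\Ric\ge-Kg$ on $M$ and set $a=\sqrt{nK}$. It costs nothing to work with $p$-forms, on which $\Delta=\dd\delta+\delta\dd=\nabla^*\nabla+W^{[p]}$. We fix a degree $p$ such that
\begin{equation}\label{W}
W^{[p]}\ge-a^2\quad\text{on }\Omega .
\end{equation}
This holds automatically for $p=0$ and $p=1$. We keep the notation $\lambda_k$, $\Gamma_k$, $\Lambda_k$, $\tau_k$ for the problems on $p$-forms. Their spectra are discrete and positive, and the eigenforms are smooth on $\overline\Omega$, see \cite{EGHMR}. Forms may be complex valued. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2$-product and norm, and omit the Riemannian measure from integrals.

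Let $E_k$ be the span of the first $k$ eigenforms of the problem under consideration. For $\omega\in E_k$, we have
\begin{equation}\label{Ek}
\|\Delta\omega\|\le\tau_k\|\omega\|,\qquad
\big\|\dd|\omega|\big\|^2\le\|\nabla\omega\|^2\le(\tau_k+a^2)\|\omega\|^2 .
\end{equation}
The first inequality is clear for \eqref{D} and \eqref{C}. For \eqref{B} it follows from $\|\Delta\omega\|^2\le\Lambda_k(\Delta\omega,\omega)\le\Lambda_k\|\Delta\omega\|\|\omega\|$. The other two follow from Kato's inequality and \eqref{W}. Multiplication by a smooth function $\Psi$ preserves the boundary conditions, and
\begin{equation}\label{Leibniz}
\Delta(\Psi\omega)=\Psi\Delta\omega-2\nabla_{\nabla\Psi}\omega+(\Delta\Psi)\omega .
\end{equation}

For smooth real functions $\varphi,\psi$, put
\[
B(\varphi,\psi)=\la\nabla\dd\varphi,\nabla\dd\psi\ra+(\Ric+Kg)(\dd\varphi,\dd\psi).
\]
This bilinear form is pointwise nonnegative and $B(\varphi,\varphi)\ge|\nabla\dd\varphi|^2$. Let $w$ be Lipschitz with compact support. Pairing the Weitzenb\"ock formula for $\dd\psi$ with the $1$-form $w\,\dd\varphi$ gives
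\begin{equation}\label{Reilly}
\int wB(\varphi,\psi)=\int\Big(\delta(w\,\dd\varphi)\Delta\psi-\nabla\dd\psi(\dd w,\dd\varphi)+Kw\la\dd\varphi,\dd\psi\ra\Big),
\end{equation}
where $\delta(w\,\dd\varphi)=w\Delta\varphi-\la\dd w,\dd\varphi\ra$.

\subsection{A common criterion for the three problems}

\begin{Lemma}\label{window}
Let $0\le\varepsilon<c$. Let $\mathcal F$ be a $k$-dimensional space of smooth $p$-forms on $\overline\Omega$ which satisfy the boundary conditions of one of the problems \eqref{D}--\eqref{B}. If $\|(\Delta-c)\omega\|\le\varepsilon\|\omega\|$ for all $\omega\in\mathcal F$, then at least $k$ terms of the corresponding sequence $(\tau_i)$ lie in $[c-\varepsilon,c+\varepsilon]$.
\end{Lemma}

\begin{proof}
We claim that there are linear functionals $x_i$ on $\mathcal F$, with no common zero other than $0$, such that
\begin{equation}\label{coeff}
\|\Delta\omega\|^2=\sum_i\tau_i^2|x_i|^2,\qquad(\Delta\omega,\omega)\le\sum_i\tau_i|x_i|^2,\qquad\|\omega\|^2\ge\sum_i|x_i|^2 .
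\end{equation}
For \eqref{D} and \eqref{C}, take the coefficients of $\omega$ in an $L^2$-orthonormal basis of eigenforms. Only the middle inequality for \eqref{C} needs an argument. Let $\Delta_D$ be the Dirichlet Laplacian and $T$ the operator associated with the form $\|\Delta\omega\|^2$ on $H^2_0$. That form is a restriction of the form of $\Delta_D^2$, so $\Delta_D^2\le T$. The square root being operator monotone, $\Delta_D\le T^{1/2}$, which is the desired inequality.

For \eqref{B}, expand $\omega=\sum_i\Lambda_ix_i\omega_i$ in $H^2_0$, where the eigenforms $\omega_i$ are chosen so that the $\Delta\omega_i$ are $L^2$-orthonormal. The first two relations in \eqref{coeff} are then equalities. Since $(\omega,\Delta\omega_i)=\Lambda_i^{-1}(\Delta\omega,\Delta\omega_i)=x_i$, the third is Bessel's inequality.

As $c>0$ and $c^2-\varepsilon^2>0$, it follows from \eqref{coeff} that
\[
\sum_i\big((\tau_i-c)^2-\varepsilon^2\big)|x_i|^2\le\|(\Delta-c)\omega\|^2-\varepsilon^2\|\omega\|^2\le0 .
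\]
Hence the coefficients $x_i$ with $|\tau_i-c|\le\varepsilon$ cannot all vanish unless $\omega=0$. There are therefore at least $k$ such indices.
\end{proof}

\subsection{The phase}

The next lemma provides a smooth substitute for a Busemann function. Its gradient bound is a version of Yau's gradient estimate, and we include the short proof.

\begin{Lemma}\label{phase}
For every $\beta>a$, there is a smooth real function $G$ on $M$ such that
\begin{equation}\label{G}
|\dd G|\le1,\qquad\Delta G=a-\mu,\qquad\text{where }\ \mu:=\beta\big(1-|\dd G|^2\big)\in[0,\beta].
\end{equation}
Moreover, every compactly supported real Lipschitz function $f$ with $\|f\|=1$ satisfies
\begin{equation}\label{mu}
\frac1\beta\|\mu f\|^2\le\int\mu f^2\le a+2\|\dd f\| .
\end{equation}
\end{Lemma}

\begin{proof}
Let $\kappa=\sqrt{\beta(\beta-a)}$. Solve $\Delta h+\kappa^2h=0$ with boundary value $1$ on each member of a smooth exhaustion of $M$, and normalize these positive solutions at a fixed point. By the Harnack inequality and elliptic estimates, a subsequence converges to a positive solution $h$ on $M$. Then $G=\beta^{-1}\log h$ satisfies $\Delta G=\beta|\dd G|^2-\beta+a$.

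We show that $e=|\dd G|^2$ is at most $1$. The Cheng--Yau estimate \cite{ChY} bounds the logarithmic gradient of a positive harmonic function at the center of a ball in terms of the radius, the dimension and a lower Ricci bound. Applied to $h(x)\cos\kappa t$ on balls of $M\times\R$ centered on $M\times\{0\}$, it shows that $e^*=\sup e$ is finite. Bochner's formula gives
\[
-\tfrac12\Delta e+\beta\la\dd e,\dd G\ra=|\nabla\dd G|^2+\Ric(\dd G,\dd G)\ge\tfrac1n\big(\beta(e-1)+a\big)^2-Ke .
\]
By the Omori--Yau principle \cite{Yau}, there is a sequence of points along which $e\to e^*$, $|\dd e|\to0$ and $\liminf\Delta e\ge0$. Thus $(\beta(e^*-1)+a)^2\le a^2e^*$. If $e^*>1$, this yields $\beta(\sqrt{e^*}+1)\le a$, which is absurd.

Finally, $\int\mu f^2=a-2\int f\la\dd f,\dd G\ra$ and $\mu^2\le\beta\mu$, which proves \eqref{mu}.
\end{proof}

We record that
\begin{equation}\label{wave}
(\Delta-\beta^2){\rm e}^{{\rm i}\beta G}=\beta\big({\rm i}a-(1+{\rm i})\mu\big){\rm e}^{{\rm i}\beta G}.
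\end{equation}

\subsection{The amplitude}

By \eqref{mu}, the error in \eqref{wave} has weighted norm $O(\beta^{3/2})$. We now reduce it to $O(\beta)$ by means of an amplitude which is small where $\dd G$ is far from being parallel. Testing Bochner's formula against a solution of an adjoint equation is an idea found in the work of Evans \cite{Ev} on Hamilton--Jacobi equations. Related Hessian estimates for entropic interpolations are due to Gigli and Tamanini \cite{GT}.

\begin{Proposition}\label{plane}
Let $\sigma>0$ with $\sigma\ge a$, and let $\beta\ge2\sigma$. There is a smooth complex function $\Psi$ on $M$ with $|\Psi|\le1$ and $|\dd\Psi|\le4\beta$ such that
\[
\|f\Psi\|\ge\tfrac12\qquad\text{and}\qquad\|f(\Delta-\beta^2)\Psi\|\le151\,\beta\sigma
\]
for every compactly supported real Lipschitz function $f$ with $\|f\|=1$ and $\|\dd f\|\le\sigma$.
\end{Proposition}

\begin{proof}
After rescaling the metric we may assume $\sigma=1$, so that $a\le1$, $K\le\frac12$ and $\beta\ge2$. Let $G$ be given by Lemma~\ref{phase}.

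\emph{Step 1: construction.} The function $\phi={\rm e}^{-\beta G}$ satisfies $|\dd\phi|\le\beta\phi$ and $(\Delta+c_0)\phi=2\beta\mu\phi\ge0$, where $c_0=\beta^2+\beta a$. If $P_t$ denotes the heat semigroup of $M$, the maximum principle on an exhaustion gives $P_t\phi\le{\rm e}^{c_0t}\phi$. Therefore
\[
v=24\beta\int_0^\infty{\rm e}^{-(c_0+24\beta)t}P_t\phi\,\dd t
\]
is a smooth solution of $(\Delta+c_0+24\beta)v=24\beta\phi$ with $0<v\le\phi$.

For smooth compactly supported $\psi$, one has $|\dd P_t\psi|\le{\rm e}^{Kt}P_t|\dd\psi|$, see \cite[Section~3.2]{BGL}. We apply this to $\psi=\chi_i\phi$, where the cut-off functions $\chi_i$ increase to $1$ and $\sup|\dd\chi_i|\to0$. Integrating in $t$ and letting $i\to\infty$, we obtain
\[
|\dd v|\le\frac{24\beta}{24\beta-K}\,\beta\phi\le2\beta\phi .
\]
Hence $\Theta=v/\phi$ satisfies $0<\Theta\le1$, $|\dd\Theta|\le3\beta$ and
\begin{equation}\label{Theta}
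\beta^{-1}\Delta\Theta+2\la\dd G,\dd\Theta\ra+2\mu\Theta=r,\qquad r:=24(1-\Theta)\in[0,24].
\end{equation}
We set $\Psi=\Theta{\rm e}^{{\rm i}\beta G}$. The bounds on $|\Psi|$ and $|\dd\Psi|$ are clear.

\emph{Step 2: the lower bound.} From \eqref{G} and \eqref{Theta}, we get
\begin{equation}\label{div}
\delta(\Theta f^2\dd G)=\frac{f^2\Delta\Theta}{2\beta}+f^2\Big(a\Theta-\frac r2\Big)-2\Theta f\la\dd f,\dd G\ra .
\end{equation}
The left-hand side has zero integral, and $\frac1{2\beta}\int f^2\Delta\Theta=\frac1\beta\int f\la\dd f,\dd\Theta\ra\le3$. Thus $12\int(1-\Theta)f^2\le3+1+2$, and $\|f\Psi\|\ge\int\Theta f^2\ge\frac12$.

\emph{Step 3: the form $\dd G$ is almost parallel.} Put
\[
X=\Big(\int\Theta^2f^2B(G,G)\Big)^{1/2},\qquad Y=\|\mu\Theta f\| .
\]
We use \eqref{Reilly} with $\varphi=\psi=G$ and $w=\Theta^2f^2$. Since $\delta(w\,\dd G)$ has zero integral, the factor $\Delta\psi$ may be replaced by $-\mu$. This gives
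\[
X^2\le K+Y^2+\int\Big(\mu\la\dd w,\dd G\ra-\nabla\dd G(\dd w,\dd G)\Big).
\]
Here $\dd w=2\Theta^2f\,\dd f+2\Theta f^2\dd\Theta$. The first summand contributes at most $2Y+2X$ to the integral. Because $\nabla\dd G(\cdot,\dd G)=-\frac1{2\beta}\dd\mu$, the second contributes
\begin{align*}
&\int\mu\Big(2\Theta f^2\la\dd\Theta,\dd G\ra+\beta^{-1}\delta(\Theta f^2\dd\Theta)\Big)\\
&\quad=\int\mu\Theta f^2(r-2\mu\Theta)-\frac1\beta\int\mu f^2|\dd\Theta|^2-\frac2\beta\int\mu\Theta f\la\dd f,\dd\Theta\ra\\
&\quad\le30Y-2Y^2,
\end{align*}
where we used \eqref{Theta}. Hence $(X-1)^2+(Y-16)^2\le257+K<17^2$, so that
\begin{equation}\label{XY}
X\le18,\qquad Y\le33 .
\end{equation}

\emph{Step 4: the Laplacian of $\Theta$.} Put
\[
U=\frac1\beta\Big(\int f^2B(\Theta,\Theta)\Big)^{1/2},\qquad V=\frac1\beta\|f\Delta\Theta\|,\qquad S=\frac1\beta\big\|f|\dd\Theta|^2\big\| .
\]
Formula \eqref{Reilly} with $\varphi=\psi=\Theta$ and $w=f^2$ gives $U^2\le V^2+6V+6U+9K$, whence $U\le V+9$. Next,
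\[
\int f^2|\dd\Theta|^4=\int\Theta\Big(f^2|\dd\Theta|^2\Delta\Theta-2f^2\nabla\dd\Theta(\dd\Theta,\dd\Theta)-2f|\dd\Theta|^2\la\dd f,\dd\Theta\ra\Big)
\]
shows that $S\le V+2U+6\le3V+24$. Since $\mu\ge0$, we also have
\[
\int f^2\nabla\dd\Theta(\dd\Theta,\dd G)=\frac12\int|\dd\Theta|^2\big(f^2(a-\mu)-2f\la\dd f,\dd G\ra\big)\le\frac32\beta S .
\]
Now we use \eqref{Reilly} with $\varphi=G$, $\psi=\Theta$ and $w=\Theta f^2$. By \eqref{div}, the first term on its right-hand side has integral at least $\beta(\frac12V^2-14V)$. Dividing by $\beta$, we find
\[
\tfrac12V^2-14V\le XU+\tfrac32S+2U+3K .
\]
With the previous bounds this becomes $V^2\le77V+435$, and so $V\le83$.

\emph{Step 5: conclusion.} It follows from \eqref{wave} and \eqref{Theta} that
\[
{\rm e}^{-{\rm i}\beta G}(\Delta-\beta^2)\Psi=(1+{\rm i})\big(\Delta\Theta+{\rm i}\beta\mu\Theta\big)+{\rm i}\beta(a\Theta-r).
\]
Therefore $\|f(\Delta-\beta^2)\Psi\|\le\beta\big(\sqrt{2(V^2+Y^2)}+24\big)\le151\beta$.
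\end{proof}

\section{Eigenvalue estimates}\label{s3}

\subsection{Inequalities of Payne--P\'olya--Weinberger and Yang type}

The results of this subsection use only the phase.

\begin{Theorem}\label{thmPPW}
Let $(M^n,g)$ be complete and noncompact with $\Ric\ge-Kg$, let $\Omega\subset M$ be a bounded domain with smooth boundary and assume \eqref{W}. Let $(\tau_k)$ be any of the sequences $(\lambda_k)$, $(\sqrt{\Gamma_k})$, $(\Lambda_k)$. Then, for all $k\ge1$,
\[
\tau_{2k}\le300(\tau_k+nK)\qquad\text{and}\qquad\tau_{k+1}\le\frac{600}k\sum_{i=1}^k(\tau_i+nK).
\]
Moreover, $\sqrt{\Gamma_k}\le\Lambda_k\le300(\sqrt{\Gamma_k}+nK)$.
\end{Theorem}

\begin{proof}
Let $\sigma=\sqrt{\tau_k+a^2}$ and apply Lemma~\ref{phase} with $\beta=12\sigma$. For $\omega\in E_k$ with $\|\omega\|=1$, we combine \eqref{Ek}, \eqref{Leibniz}, \eqref{wave} and \eqref{mu}, the latter with $f=|\omega|$ extended by zero. This gives
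\[
\big\|(\Delta-\beta^2)({\rm e}^{{\rm i}\beta G}\omega)\big\|\le\sigma^2+3\beta\sigma+\sqrt2\,\beta\sqrt{3\beta\sigma}\le139\sigma^2 .
\]
By Lemma~\ref{window} with $\mathcal F={\rm e}^{{\rm i}\beta G}E_k$, at least $k$ of the $\tau_i$ lie in $[5\sigma^2,283\sigma^2]$. As $\tau_k\le\sigma^2$, we get $\tau_{2k}\le283\sigma^2$.

Next let $l=\lceil(k+1)/2\rceil$. Then $\tau_{k+1}\le\tau_{2l}\le300(\tau_l+nK)$, and $\tau_i\ge\tau_l$ for at least $k/2$ indices $i\le k$. This proves the second inequality.

Finally, $\sqrt{\Gamma_k}\le\Lambda_k$ follows from \eqref{Ek} and the min-max principle. Problems \eqref{C} and \eqref{B} have the same boundary conditions, so the space $\mathcal F$ built from the eigenforms of \eqref{C} can be used in Lemma~\ref{window} for \eqref{B}. This gives the last inequality.
\end{proof}

\begin{Remarks}\leavevmode
\begin{enumerate}
\item The last statement reverses, up to a numerical factor and the curvature term, the inequality $\Gamma_1<\Lambda_1^2$ of \cite{EGHMR}.
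\item Noncompactness is necessary. If $\Omega$ is the complement of a small cap in the unit sphere, then $\lambda_2\ge n$ while $\lambda_1$ is arbitrarily small. Replacing the cap by a cylindrical end shows that the term $nK$ cannot be removed either.
\end{enumerate}
\end{Remarks}

\begin{Theorem}\label{thmYang}
Under the assumptions of Theorem~\ref{thmPPW}, we have
\[
\sum_{i=1}^k(\lambda_{k+1}-\lambda_i)^2\le C\sum_{i=1}^k(\lambda_{k+1}-\lambda_i)(\lambda_i+nK)
\]
with $C=108$. If $K=0$, one can take $C=48$.
\end{Theorem}

\begin{proof}
Put $z_i=\lambda_{k+1}-\lambda_i$ and $s_i=a+2\sqrt{\lambda_i+a^2}$. Sums over $i$ run from $1$ to $k$, and we may assume $z_1>0$. Define $s>a$ by $s^2\sum z_i=\sum z_is_i^2$ and apply Lemma~\ref{phase} with $\beta=2s$.

We first recall the commutator argument of \cite{Yang,HS}. Let $(\omega_l)$ be a real orthonormal basis of eigenforms and $g_{il}=(G\omega_i,\omega_l)$. By \eqref{Leibniz},
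\begin{align*}
A_i&:=\sum_l(\lambda_l-\lambda_i)g_{il}^2=\int|\dd G|^2|\omega_i|^2,\\
B_i&:=\sum_l(\lambda_l-\lambda_i)^2g_{il}^2=\|(\Delta G)\omega_i-2\nabla_{\nabla G}\omega_i\|^2 .
\end{align*}
Then $\sum(z_i^2A_i-z_iB_i)=\sum_i\sum_lz_iz_l(\lambda_l-\lambda_i)g_{il}^2\le0$, because the terms with $l\le k$ cancel in pairs and the others are nonpositive.

By \eqref{mu}, we have $A_i\ge1-s_i/\beta$ and $\sqrt{B_i}\le s_i+\sqrt{\beta s_i}$. The Cauchy--Schwarz inequality gives $\sum z_is_i\le s\sum z_i$. Since $z_i$ is nonincreasing and $s_i$ is nondecreasing, Chebyshev's sum inequality then gives $\sum z_i^2s_i\le s\sum z_i^2$. Using Minkowski's inequality, we conclude that
\[
\tfrac12\sum z_i^2\le\sum z_iB_i\le(1+\sqrt2)^2\sum z_is_i^2\le6\sum z_is_i^2 .
\]
It remains to note that $s_i^2\le9(\lambda_i+nK)$, and that $s_i^2=4\lambda_i$ if $K=0$.
\end{proof}

\subsection{Gaps between eigenvalues}

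Using the amplitude as well, we get an estimate which is stronger than \eqref{main} for large indices.

\begin{Theorem}\label{thmGap}
Under the assumptions of Theorem~\ref{thmPPW}, we have, for all $j,k\ge1$,
\[
\sqrt{\tau_{j+k}}\le\sqrt{\tau_j}+500\sqrt{\tau_k+nK}.
\]
\end{Theorem}

\begin{proof}
Let $\sigma=\sqrt{\tau_k+a^2}$ and $\beta=\sqrt{\tau_j}+321\sigma$, and take $\Psi$ from Proposition~\ref{plane}. For $\omega\in E_k$ with $\|\omega\|=1$, we apply that proposition to $f=|\omega|$. Together with \eqref{Ek} and \eqref{Leibniz}, it gives $\|\Psi\omega\|\ge\frac12$ and
\[
\|(\Delta-\beta^2)(\Psi\omega)\|\le\sigma^2+8\beta\sigma+151\beta\sigma\le320\beta\sigma\|\Psi\omega\| .
\]
In particular, $\Psi E_k$ has dimension $k$. By Lemma~\ref{window}, at least $k$ of the $\tau_i$ lie in $[\beta^2-320\beta\sigma,\beta^2+320\beta\sigma]$. The left endpoint exceeds $\tau_j$, hence $\tau_{j+k}\le(\beta+160\sigma)^2$.
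\end{proof}

\begin{Remark}
For $k=1$, Theorem~\ref{thmGap} and Weyl's law give $\tau_{j+1}-\tau_j=O(j^{1/n})$. This is the order of magnitude of the gap estimates of Chen, Zheng and Yang \cite{CZY} for the membrane.
\end{Remark}

\subsection{Manifolds with nonnegative Ricci curvature}

We now find the best bound for $\lambda_k/\lambda_1$. We push the first eigenform forward by a Busemann function and then compare multiples of a Pr\"ufer angle. The latter device comes from the work of Ashbaugh and Benguria \cite{AB89} on one-dimensional Schr\"odinger operators.

\begin{Theorem}\label{thmSharp}
Let $(M^n,g)$ be complete and noncompact with $\Ric\ge0$, and let $\Omega\subset M$ be a bounded domain with smooth boundary on which $W^{[p]}\ge0$. Then
\[
\lambda_k\le(2k-1)^2\lambda_1\qquad\text{for all }k\ge1 .
\]
For $p=0$, the constant is optimal for every $k$ and every $n\ge2$, even among manifolds of nonnegative sectional curvature.
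\end{Theorem}

We begin with the one-dimensional statement.

\begin{Lemma}\label{ode}
Let $\varepsilon>0$. Let $\rho>0$ and $J$ be smooth functions on $\R$ such that $\rho'/\rho+t/\varepsilon$ is bounded, $J(t)\to0$ as $t\to-\infty$, and
\begin{equation}\label{system}
\rho'\ge2J,\qquad J'\ge J^2/\rho-\rho .
\end{equation}
For every real $m>2k-1$, there are $k$ nonzero locally Lipschitz functions $F_1,\dots,F_k$ such that $F_iF_l=0$ for $i\ne l$, all $F_l$ and $F_l'$ grow at most exponentially, and
\[
\int_\R F_l'^2\rho\le(m^2-1)\int_\R F_l^2\rho .
\]
\end{Lemma}

\begin{proof}
Define $\theta\in(-\frac\pi2,\frac\pi2)$ by $\tan\theta=-J/\rho$, and let $H=\rho'/\rho+2\tan\theta$. Then \eqref{system} becomes
\begin{equation}\label{prufer}
H\ge0,\qquad\theta'\le1-H\sin\theta\cos\theta .
\end{equation}
The first inequality implies that $\theta\to\frac\pi2$ as $t\to+\infty$. As $t\to-\infty$, we have $-J(t)\le\int_{-\infty}^t\rho=o(\rho(t))$, so $\limsup\theta\le0$.

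Put $\theta_l=(2l-1)\pi/(2m)$ for $1\le l\le k$, so that $\theta_k<\frac\pi2$. Let $t_l$ be the first time at which $\theta=\theta_l$. Set $I_1=(-\infty,t_1)$. For $l\ge2$, set $I_l=(t_l^-,t_l)$, where $t_l^-$ is the last time before $t_l$ at which $\theta=\theta_{l-1}$. These intervals are disjoint.

For $x\in[0,\theta_k]$ different from the $\theta_l$, let
\[
\Phi(x)=\frac{\cos mx}{\cos x},\qquad Q(x)=-\frac{\Phi'(x)}{\Phi(x)}=m\tan mx-\tan x .
\]
A direct computation gives
\begin{gather}
Q'=\frac{m^2}{\cos^2mx}-\frac1{\cos^2x}=m^2-1+Q^2+2Q\tan x,\label{Q1}\\
Q-Q'\sin x\cos x=\frac{m(\sin2mx-m\sin2x)}{2\cos^2mx}.\label{Q2}
\end{gather}
We have $|\sin mz|\le m\sin z$ on $[0,\frac\pi2]$. Indeed, this follows from concavity when $mz\le\frac\pi2$, and from $m\sin z\ge2mz/\pi\ge1$ otherwise. Consequently
\[
|\cos mx|=|\sin m(\theta_k-x)|\le m\sin(\theta_k-x)\le m\cos x ,
\]
and \eqref{Q1} is nonnegative. Likewise $|\sin2mx|\le m\sin2x$, by taking $z=2x$ if $x\le\frac\pi4$ and $z=2(\theta_k-x)$ otherwise. So \eqref{Q2} is nonpositive.

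On $I_l$, let $y=Q(\max(\theta,0))$, which is locally Lipschitz. Where $\theta>0$, relations \eqref{prufer}--\eqref{Q2} give
\begin{equation}\label{riccati}
y'-y^2+\frac{\rho'}\rho y\le Q'-Q^2-2Q\tan\theta+H\big(Q-Q'\sin\theta\cos\theta\big)\le m^2-1 .
\end{equation}
Almost everywhere on $\{\theta\le0\}$, the left-hand side vanishes. Define $F_l=\exp(-\int y)$ on $I_l$ and $F_l=0$ elsewhere. By \eqref{riccati}, we have $-(\rho F_l')'\le(m^2-1)\rho F_l$ on $I_l$.

Near a finite endpoint of $I_l$, we have $\theta>0$, hence $\theta'\le1$, and
\[
\big(\log(F_l/|\Phi(\theta)|)\big)'=-y(1-\theta').
\]
Since $y>0$ near the right endpoint and $y<0$ near a finite left endpoint, the quotient $F_l/|\Phi(\theta)|$ stays bounded there. Thus $F_l$ tends to $0$ and $F_l'=-yF_l$ stays bounded. Near $-\infty$ the function $y$ is bounded, so $F_1$ and $F_1'$ grow at most exponentially, while $\rho$ has Gaussian decay. Multiplying the differential inequality by $F_l$ and integrating by parts completes the proof.
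\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmSharp}]
We rescale so that $\lambda_1=1$ and let $\omega$ be a real first eigenform. Let $b(x)=\lim_{t\to\infty}(t-d(x,c(t)))$ be the Busemann function of a ray $c$. It is Lipschitz with $|\dd b|=1$ almost everywhere. By Cheeger and Gromoll \cite{CG}, it is subharmonic, that is, $\int\la\dd b,\dd w\ra\le0$ for all compactly supported Lipschitz functions $w\ge0$.

Let $\eta$ be the centered Gaussian density on $\R$ with variance $\varepsilon$, and set
\[
\rho(t)=\int_\Omega\eta(t-b)|\omega|^2,\qquad J(t)=\int_\Omega\eta(t-b)\la\nabla_{\nabla b}\omega,\omega\ra .
\]
The choice $w=\eta(t-b)|\omega|^2$ gives $\rho'\ge2J$. Testing $\Delta\omega=\omega$ against $\eta(t-b)\omega$ and using the Cauchy--Schwarz inequality gives
\[
J'+\rho=\int_\Omega\eta(t-b)\big(|\nabla\omega|^2+\la W^{[p]}\omega,\omega\ra\big)\ge J^2/\rho .
\]
The remaining assumptions of Lemma~\ref{ode} hold because $b$ is bounded on $\Omega$.

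Fix $m>2k-1$ and $\varepsilon<1/(m^2-1)$. Every $F$ in the span of $F_1,\dots,F_k$ satisfies $\int F'^2\rho\le(m^2-1)\int F^2\rho$. Put $\widetilde F=F*\eta$. Jensen's inequality and the Gaussian Poincar\'e inequality $F^2*\eta-\widetilde F^2\le\varepsilon\,(F'^2*\eta)$ give
\[
\|\widetilde F'(b)\omega\|^2\le(m^2-1)\int F^2\rho,\qquad
\|\widetilde F(b)\omega\|^2\ge\big(1-\varepsilon(m^2-1)\big)\int F^2\rho .
\]
So the forms $\alpha=\widetilde F(b)\omega$ make up a $k$-dimensional subspace of $H^1_0$. Testing $\Delta\omega=\omega$ against $\widetilde F(b)^2\omega$, we get
\[
\|\dd\alpha\|^2+\|\delta\alpha\|^2=\|\alpha\|^2+\|\widetilde F'(b)\omega\|^2 .
\]
By the min-max principle,
\[
\lambda_k\le1+\frac{m^2-1}{1-\varepsilon(m^2-1)} .
\]
Letting $\varepsilon\to0$ and then $m\to2k-1$ proves the inequality.

To prove optimality, choose a smooth concave function $\varphi$ on $[0,\infty)$ with $\varphi(r)=r$ near $0$ and $\varphi=1$ on $[2,\infty)$. Set $\varphi_\ell(r)=\ell\varphi(r/\ell)$. The metric $\dd r^2+\varphi_\ell^2g_{\mathbb S^{n-1}}$ on $\R^n$ is complete and has nonnegative sectional curvature. Take $\Omega=\{r<\frac\pi2\}$ and let $\ell\to0$.

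The eigenvalues belonging to nonconstant spherical harmonics are at least $(n-1)/\ell^2$. The radial solution of $\Delta u=\lambda u$ with $u(0)=1$ satisfies
\[
u'(r)=-\lambda\varphi_\ell(r)^{1-n}\int_0^r\varphi_\ell^{n-1}u,\qquad\text{so}\qquad|u'(r)|\le|\lambda|\,r\max_{[0,r]}|u| .
\]
Hence $u(2\ell)\to1$ and $u'(2\ell)\to0$, locally uniformly in $\lambda\in\mathbb C$. Since $u''=-\lambda u$ for $r\ge2\ell$, the entire function $\lambda\mapsto u(\frac\pi2)$ converges locally uniformly to $\cos(\frac\pi2\sqrt\lambda)$. Its zeros are the radial eigenvalues, so Hurwitz's theorem gives $\lambda_k\to(2k-1)^2$ for each $k$.
\end{proof}

\begin{Remarks}\leavevmode
\begin{enumerate}
\item In the last example, $\sqrt{\lambda_{j+k}}-\sqrt{\lambda_j}\to2k$ and $\sqrt{\lambda_k}\to2k-1$. Thus, for the membrane and $K=0$, Theorem~\ref{thmGap} is optimal for all $j$ and $k$ up to its numerical constant.
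\item The same example shows that the constant in Theorem~\ref{thmYang} is at least $8$ in every dimension. In particular, the factor $1/n$ of the Euclidean inequality \eqref{ppw} cannot be retained under the sole assumption $\Ric\ge0$.
\end{enumerate}
\end{Remarks}

\end{document}
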